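# Stability of solitary waves through collisions for fractional and generalised Korteweg–de Vries equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_tu+\partial_x(-|D|^\alpha u+u^p)=0$ for $1<\alpha<2$ and $p=2,3$. We determine which sums of well separated solitary waves are stable in the energy space for positive times: the speeds must be nondecreasing from left to right, and waves of equal speeds must have the same sign. In particular, any number of waves with the same sign and close speeds survive all their collisions, even under perturbations much larger than the differences of their speeds. The waves follow an $N$-body problem with potential $|z|^{-1-\alpha}$. For the quartic generalised KdV equation we prove the corresponding stability through collisions, together with asymptotic stability.

## 1. Introduction

### 1.1. The equation

We study real solutions of
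$$\partial_tu+\partial_x(-|D|^\alpha u+u^p)=0,\qquad (t,x)\in\mathbb R^2,\tag{1.1}$$
in a fractional range and a local range:
$$\text{(F)}\quad 1<\alpha<2,\ p\in\{2,3\};\qquad\qquad\text{(L)}\quad \alpha=2,\ p\in\{2,3,4\}.$$
Range (F) consists of the fractional KdV and fractional modified KdV equations. Only the cases $\alpha=2$, $p=2,3$ are known to be integrable. All these equations are mass-subcritical and globally well-posed in $H^{\alpha/2}$ (Appendix A), whose norm we write $\|\cdot\|$. They conserve
$$M(u)=\frac12\int u^2,\qquad E(u)=\frac12\int u|D|^\alpha u-\frac1{p+1}\int u^{p+1}.$$

### 1.2. Ground states and solitary waves

Let $Q$ be the positive even ground state of $|D|^\alpha Q+Q=Q^p$ [FL], and $Q_c(x)=c^{1/(p-1)}Q(c^{1/\alpha}x)$. Then $Q_c(x-ct)$ solves (1.1), and so does its opposite when $p=3$. The mass $m(c)=M(Q_c)$ satisfies $m'>0$.

A *configuration* consists of $N\ge2$ speeds $\bar c_j>0$ and signs $\sigma_j=\pm1$, with $\sigma_j=1$ if $p$ is even. We put
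$$T(c,z)=\sum_{j=1}^N\sigma_jQ_{c_j}(\cdot-z_j),\qquad d(z)=\min_j\,(z_{j+1}-z_j).$$

**Definition 1.** A configuration is *stable* if for every $\eta>0$ there is $\delta>0$ with the following property. If $\|u(0)-T(\bar c,y)\|\le\delta$ and $d(y)\ge1/\delta$, then for each $t\ge0$ there is $z$ with $\|u(t)-T(\bar c,z)\|\le\eta$ and $d(z)\ge1/\eta$.

It is *admissible* if $\bar c_1\le\dots\le\bar c_N$, and $\sigma_j=\sigma_{j+1}$ whenever $\bar c_j=\bar c_{j+1}$.

### 1.3. Collisions and main theorems

Eychenne and Valet [EV1] constructed, for $p=3$ in range (F), a solution made of two waves with opposite signs and the same limiting speed. They asked what happens at $+\infty$ to a solution which is a sum of two solitary waves at $-\infty$. When the speeds are close, this is a question about a neighbourhood of a configuration with equal speeds. In such a neighbourhood the actual speeds come in any order, so the waves can collide.

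**Theorem 2.** *In range* (F), *a configuration is stable if and only if it is admissible. If all speeds are equal and all signs are equal, stability holds for all $t\in\mathbb R$.*

To describe the motion, let
$$k_\alpha=\frac{\Gamma(1+\alpha)}{\pi}\sin\frac{\pi\alpha}2,\qquad \kappa(c)=k_\alpha\Big(\int Q_c\Big)^2,\qquad U(z)=\sum_{i<j,\ \bar c_i=\bar c_j}\frac{\sigma_i\sigma_j\,\kappa(\bar c_j)}{(z_j-z_i)^{1+\alpha}}.$$

**Theorem 3.** *Fix an admissible configuration in range* (F). *There are $C,\delta_0>0$ such that, if $0<\delta\le\delta_0$ and*
$$e:=\|u(0)-T(\gamma,y)\|\le\delta,\qquad|\gamma-\bar c|\le\delta,\qquad d(y)\ge\delta^{-2/(1+\alpha)},$$
*then there are a continuous function $c(t)$ and a $C^1$ function $z(t)$ satisfying, for all $t\ge0$,*
$$\|u(t)-T(c,z)\|+|\dot z-c|\le C(e+\delta^{5/4}),\qquad|c-\bar c|\le C\delta,\qquad d(z)\ge C^{-1}\delta^{-2/(1+\alpha)}.\tag{1.2}$$
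*As $t\to+\infty$, $d(z(t))\to\infty$ and $c(t)$ has a limit $c^+$. Moreover, the total variation on $[0,\infty)$ of*
$$m(c_j(t))+\int_0^t\partial_jU(z(s))\,ds\tag{1.3}$$
*is $o(\delta)$ as $\delta\to0$, uniformly in $u$.*

This answers the question of [EV1] for waves of the same sign and close speeds.

**Corollary 4.** *In range* (F), *take $\sigma_j=\bar c_j=1$ and $|\gamma-\bar c|\le\delta\le\delta_0$. Assume that $\|u(t)-T(\gamma,y(t))\|\to0$ and $d(y(t))\to\infty$ as $t\to-\infty$. Then (1.2) holds on $\mathbb R$ with $e=0$, and the $N$ waves separate as $t\to+\infty$.*

*If $N=2$ and $\gamma=(1+\delta,1-\delta)$, the waves exchange their speeds without crossing:*
$$c^+=(1-\delta,1+\delta)+O(\delta^{3/2}),\qquad\min_t\,(z_2-z_1)=(1+o(1))\Big(\frac{\kappa(1)}{m'(1)\delta^2}\Big)^{1/(1+\alpha)}.$$

In the local case we also show that the radiation leaves the waves. The main case is the non-integrable one, $p=4$.

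**Theorem 5.** *In range* (L), *take $\sigma_j=\bar c_j=1$. There are $C,\delta_0>0$ such that, if $\|u(0)-T(\bar c,y)\|\le\delta\le\delta_0$ and $d(y)\ge2|\log\delta|$, then there is $z(t)$ with*
$$\|u(t)-T(\bar c,z(t))\|\le C\delta,\qquad d(z(t))\ge2|\log\delta|-C\qquad\text{for all }t\in\mathbb R.$$
*As $t\to+\infty$, $d(z(t))\to\infty$, and $\|u(t)-T(c^+,z(t))\|_{H^1(x>t/2)}\to0$ for some $c^+$.*

### 1.4. Related results

For $\alpha=2$, Martel, Merle and Tsai [MMT] proved stability and asymptotic stability for strictly increasing speeds. For the Benjamin–Ono equation see [KM, GTT]. No collision occurs in these results, and the neighbourhoods depend on the differences of speeds.

Mizumachi [Mi] proved that two gKdV waves with close speeds repel each other. Martel and Merle [MM2] described their collision for $p=4$, proved that it is inelastic, and showed stability under perturbations small compared with the difference of speeds. Pilod and Valet [PV] treated two waves of the Zakharov–Kuznetsov equation. These works are more precise than ours on the pure two-wave solution. Theorem 5 allows any number of waves, and its neighbourhood does not depend on the differences of speeds.

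Uniform stability of multi-solitons is known for integrable equations [KT, KV, BKV], and soliton resolution is known for Benjamin–Ono [GGM]. For non-integrable nonlocal equations, special multi-wave solutions were constructed in [E, EV1, LW], following [M1, Ng] in the local case. To our knowledge no collision had been described in range (F).

We do not treat collisions of waves with opposite signs or with distant speeds. For $\alpha<2$ we do not prove that the remainder tends to zero near the waves.

### 1.5. Ideas of the proof

Write $u=T(c,z)+\varepsilon$. In range (F) the forces between the waves have size $\nu=d^{-2-\alpha}$. They are repulsive, so $\int\nu\,dt$ is controlled by the changes in the speeds. We have no other bound on the duration of the interaction. Every error in the energy estimate for $\varepsilon$ must therefore be absorbed by a flux or carry a factor $\nu$.

We use a weighted energy as in [M1, MM2, EV1], with the interaction term inserted as in [MN, EV1]. The weights of [KMR, EV1] give errors $d^{-1-\alpha}\|\varepsilon\|^2$, which are too large by a factor $d$. Our main new tool is a family of moving weights whose derivative is of order $\nu\langle x-z_j\rangle^{1+\alpha}$ near each wave. This is small enough for the potential terms and large enough to absorb the tails of the commutators.

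The speeds $c_j$ are defined through local masses, which makes $\dot c_j$ integrable. The one remaining linear term is removed with a truncated primitive of $\partial_cQ_c$. Related corrections appear in [BSS, J]. No refined approximate solution is needed.

For $\alpha=2$ the same functional, with other weights, is combined with the virial estimate of [MM1, M2].

### 1.6. Outline of the paper

Section 2 collects facts on $Q$. Section 3 constructs the weights, and Section 4 decomposes the solution. Sections 5 and 6 treat ranges (F) and (L). The appendices contain the Cauchy theory, the commutator estimates and the coercivity of the functional.

### 1.7. Notations

We write $A=|D|^\alpha$, $f(u)=u^p$ and $F(u)=u^{p+1}/(p+1)$. For $\alpha<2$,
$$Av(x)=\mathrm{p.v.}\int(v(x)-v(x-y))J(y)\,dy,\qquad J(y)=k_\alpha|y|^{-1-\alpha}.$$
The $L^2$ product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$. We put $\|v\|_a^2=\int av^2$ for a weight $a$, and $\langle x\rangle=(1+x^2)^{1/2}$. Vectors carry the maximum norm, and $\rho(x)=\min_j|x-z_j|$.

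The constants $C$, $\lambda>0$ and those in $\lesssim$, $\approx$ depend on $\alpha$, $p$ and the configuration. A subscript $B$ allows dependence on the parameter $B$ introduced below.

## 2. Ground state

Let $\Lambda Q_c=\partial_cQ_c$ and $L_c=A+c-f'(Q_c)$. Then
$$L_cQ_c'=0,\qquad L_c\Lambda Q_c=-Q_c,\qquad\langle Q_c,\Lambda Q_c\rangle=m'(c),\qquad\int Q_c^p=c\int Q_c.$$

**Proposition 6.** (i) [FL, W] *We have $Q\in H^\infty$. If $Y\in L^2$ is odd and $\langle Y,Q_c'\rangle\ne0$, then*
$$\langle L_cv,v\rangle\ge\lambda\|v\|^2-C\langle v,Q_c\rangle^2-C\langle v,Y\rangle^2.$$
(ii) [EV2] *In range* (F), *$|\partial_x^kQ_c|+|\partial_x^k\Lambda Q_c|\lesssim\langle x\rangle^{-1-\alpha-k}$ for each $k$, and*
$$Q_c'(x)\sim-(1+\alpha)k_\alpha c^{-2}\Big(\int Q_c^p\Big)x^{-2-\alpha}\qquad(x\to+\infty).$$

**Proposition 7** ([MM1, Proposition 3], proved in [M2]). *In range* (L), *if $\langle w,Q\rangle=\langle w,xQ\rangle=0$, then*
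$$H^*(w):=\frac12\int\Big(3w_x^2+w^2-f'(Q)w^2+xQ'f''(Q)w^2\Big)-\frac{2(p-3)}{\|Q\|_2^2}\langle w,Q^p\rangle\langle w,xQ'\rangle\ge\lambda\|w\|_{H^1}^2.$$

## 3. Construction of the weights

This section concerns range (F). Let $z(t)$ be $C^1$, with $\frac34\min\bar c\le\dot z_j\le2\max\bar c$. Let $B\ge1$, and assume that $d=d(z)$ is large depending on $B$. Put
$$\nu=d^{-2-\alpha},\qquad\ell=\frac{\min\bar c}{16\max\bar c}\,d,\qquad\beta=\frac{1+\alpha}2\in(1,\alpha),$$
$$h(s)=\begin{cases}s^{1+\alpha}\ell^{-2-\alpha},&0\le s\le\ell,\\(s-\ell+\ell^{1/\beta})^{-\beta},&s\ge\ell,\end{cases}\qquad\omega(x)=h(B+\rho(x)).$$
For all $s\geq 0$, $h(s)$ is at most $s^{1+\alpha}\ell^{-2-\alpha}$ and at most $((s-\ell)_++\ell^{1/\beta})^{-\beta}$. Since $\ell^{1/\beta}\ge B$, it follows that
$$h(s')\le h(s)\Big[\Big(1+\frac{|s'-s|}{s}\Big)^{1+\alpha}+\Big(1+\frac{|s'-s|}B\Big)^\beta\Big].\tag{3.1}$$
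We write $a\in\mathcal W$ if $|\partial_x^ka|\lesssim B^{-k}\omega$ for $k=0,1,2$.

For $D\in[\ell,\infty]$, let $\tau=\int_\ell^Dh$, so that $\tau\le\frac12$. Define $\Psi_D(s)=0$ for $s\le0$, $\Psi_D(s)=1$ for $s\ge D$, and
$$\Psi_D(s)=(1-\tau)(s/\ell)^{2+\alpha}\ \text{ on }[0,\ell],\qquad\Psi_D(s)=1-\int_s^Dh\ \text{ on }[\ell,D].$$
With $D_k=(z_{k+1}-z_k)/2$, put
$$\Phi_0^0=1-\Psi_\infty(z_1-x),\qquad\Phi_N^0=\Psi_\infty(x-z_N),$$
$$\Phi_k^0=\tfrac12\big(\Psi_{D_k}(x-z_k)+1-\Psi_{D_k}(z_{k+1}-x)\big)\qquad(0<k<N).$$
Let $\Phi_k=\Phi_k^0*B^{-1}\varrho(\cdot/B)$, where $\varrho$ is a smooth probability density supported in $[-1,1]$ and positive on $(-1,1)$. The functions
$$\chi_0=1-\Phi_0,\qquad\chi_j=\Phi_{j-1}-\Phi_j\quad(1\le j\le N),\qquad\chi_{N+1}=\Phi_N$$
are nonnegative and have sum $1$.

**Lemma 8.** *The functions $\partial_x\Phi_k$ and $-\partial_t\Phi_k$ are nonnegative and belong to $\mathcal W$, and*
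$$\sum_k\partial_x\Phi_k\approx-\sum_k\partial_t\Phi_k\approx\omega.$$
*Let $r=\langle\rho\rangle^{-1-\alpha}$ and $g_j=(d+|x-z_j|)^{-2-\alpha}\le\nu$. For $1\le j\le N$ and all $k$,*
$$\omega r\lesssim_B\nu,\qquad|\chi_k-\delta_{jk}|\langle x-z_j\rangle^{-2-\alpha}\lesssim_Bg_j,\qquad\|g_j\|_{1/\omega}^2\lesssim\nu,\tag{3.2}$$
$$\big\|(\chi_k-\delta_{jk})\langle x-z_j\rangle^{-1-\alpha}\big\|_2\lesssim_Bd^{-1/2-\alpha}.\tag{3.3}$$

*Proof.* We have $0\le\partial_D\tau\le1/\ell$ and $|\partial_\ell\tau|\le1/\ell$. Differentiating the two formulas for $\Psi_D$ gives, on $(0,D)$,
$$\partial_s\Psi_D\approx h,\qquad0\le-\partial_D\Psi_D\le\partial_s\Psi_D,\qquad|\partial_\ell\Psi_D|\le2\partial_s\Psi_D.$$
Hence $\sum_k\partial_x\Phi_k^0\approx h(\rho)$. Also $-\partial_t\Phi_k^0=v_k\,\partial_x\Phi_k^0$ almost everywhere, where $v_k$ differs from a convex combination of the $\dot z_j$ by at most $2|\dot\ell|\le\frac14\min\bar c$. Thus $v_k\approx1$.

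By (3.1), $h(\rho(y))\lesssim\omega(x)$ for $|y-x|\le B$, and the reverse bound holds if in addition $\rho(y)\ge B/4$. The first assertions follow by convolution.

The bound $h(s)\le s^{1+\alpha}\ell^{-2-\alpha}$ gives $\omega r\lesssim_B\nu$. Since $\Phi_k^0(z_j)$ equals $1$ for $k<j$ and $0$ for $k\ge j$, it also gives
$$|\chi_k-\delta_{jk}|\lesssim_B\min\big(1,\nu\langle x-z_j\rangle^{2+\alpha}\big).$$
This yields the second bound of (3.2), and (3.3). Finally, $h(s)\ge s^{-\beta}$ for $s\ge\ell$, so
$$\int\frac{g_j^2}\omega\lesssim\nu\int(B+\rho)^{-1-\alpha}+\int(d+|x|)^{\beta-4-2\alpha}\lesssim\nu.\qquad\square$$

Put $\mathcal D(v)=\|v\|_\omega^2+\|Av\|_\omega^2$. The next lemma is proved in Appendix B.

**Lemma 9.** *Let $v\in H^\infty$. If $0\le a\in\mathcal W$, and $\phi$ is bounded with $\phi_x\in\mathcal W$, then*
$$\langle av,Av\rangle\ge-CB^{-\alpha}\|v\|_\omega^2,\qquad\big\|\partial_x[A,\phi]v-\alpha\phi_xAv\big\|_{1/\omega}\lesssim B^{-\alpha/2}\mathcal D(v)^{1/2},$$
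$$\langle\phi v,\partial_xAv\rangle=-\tfrac{\alpha+1}2\langle\phi_xv,Av\rangle+O\big(B^{-\alpha/2}\mathcal D(v)\big).$$

## 4. Modulation

Given $(c,z)$, write
$$R_j=\sigma_jQ_{c_j}(\cdot-z_j),\quad\Lambda R_j=\partial_{c_j}R_j,\quad L_j=A+c_j-f'(R_j),\quad R=\sum_jR_j,\quad\varepsilon=u-R.$$

**Proposition 10.** *In range* (F), *let $e=\|u-T(\gamma,y)\|$, $|\gamma-\bar c|$ and $1/d(y)>0$ be small. There is a unique $(c,z)$ near $(\gamma,y)$ such that*
$$\langle u,Q'_{\bar c_j}(\cdot-z_j)\rangle=0,\qquad\langle\varepsilon,R_j\rangle+\frac12\int\chi_j\varepsilon^2=0\qquad(1\le j\le N).\tag{4.1}$$
*It satisfies $|z-y|+|c-\gamma|+\|\varepsilon\|\lesssim e+d(y)^{-1-\alpha}$. The parameters depend only on $u$. Moreover $z$ is a $C^1$ function of $u$, and $c$ is locally Lipschitz.*

*Proof.* At $z_j=y_j$, the first expression is $O(e+d(y)^{-1-\alpha})$ by parity, and its $z_j$-derivative is close to $\sigma_j\|Q'_{\bar c_j}\|_2^2$. This determines $z$, and hence the $\chi_j$. At $c=\gamma$ the second expressions obey the same bound, and their Jacobian in $c$ is close to $-\operatorname{diag}(m'(\bar c_j))$. The inverse function theorem applies. Two ordered, widely separated sums which are close in norm have close positions, so $(c,z)$ does not depend on $(\gamma,y)$. $\square$

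The following identities hold in both ranges, for a smooth solution and any Lipschitz $(c(t),z(t))$. Put $\mu_j=\dot z_j-c_j$ and
$$G=f(R)-\sum_jf(R_j),\qquad n=f(u)-\sum_jf(R_j),\qquad q_j=f(u)-f(R)-f'(R_j)\varepsilon,$$
$$P=F(u)-F(R)-\varepsilon\sum_jf(R_j),\qquad\mathcal F_j=\langle G,\partial_xR_j\rangle.$$
Then $n=f'(R_j)\varepsilon+q_j+G$ for each $j$, and
$$\varepsilon_t=\partial_x(A\varepsilon-n)+\mathfrak m,\qquad\mathfrak m=\sum_j(\mu_j\part\!ial_xR_j-\dot c_j\Lambda R_j).\tag{4.2}$$
Since $L_j\partial_xR_j=0$,
$$\frac d{dt}\langle\varepsilon,R_j\rangle=\mathcal F_j+\langle q_j-\mu_j\varepsilon,\partial_xR_j\rangle+\dot c_j\langle\varepsilon,\Lambda R_j\rangle+\langle\mathfrak m,R_j\rangle.\tag{4.3}$$
For bounded weights $\phi(t,x)$ and $\psi(t,x)$, let
$$\mathcal L(\phi,\psi)=\frac12\langle\phi\varepsilon,A\varepsilon\rangle-\int\phi P+\frac12\int\psi\varepsilon^2.$$
For $\partial=\partial_t$ or $\partial_x$ we have $\partial P=n\,\partial\varepsilon+\sum_jq_j\,\partial R_j$. Together with (4.2) and integration by parts, this gives
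$$\frac{d}{dt}\mathcal L=\mathcal J+\sum_j\Big[\langle(c_j\phi-\psi)q_j,\partial_xR_j\rangle+\mu_j\langle W_j,\partial_xR_j\rangle-\dot c_j\langle W_j,\Lambda R_j\rangle\Big],\tag{4.4}$$
where
$$W_j=\phi\big(A\varepsilon-f'(R_j)\varepsilon-G\big)+\psi\varepsilon+\tfrac12[A,\phi]\varepsilon,$$
$$\begin{aligned}\mathcal J={}&\tfrac12\langle\phi_t\varepsilon,A\varepsilon\rangle-\int\phi_tP-\tfrac12\int\phi_x(A\varepsilon-n)^2-\tfrac12\langle\partial_x[A,\phi]\varepsilon,A\varepsilon-n\rangle\\&+\tfrac12\int\psi_t\varepsilon^2+\langle\psi\varepsilon,\partial_xA\varepsilon\rangle+\int\psi_x(\varepsilon n-P).\end{aligned}$$

## 5. Proof of Theorems 2 and 3

### 5.1. Bootstrap setting

Assume (F) and $\bar c_1\le\dots\le\bar c_N$. The signs are arbitrary until Section 5.4. Let $u$ be a smooth solution, decomposed as in Proposition 10, such that on $[0,t_*]$
$$\|\varepsilon\|+|c-\bar c|+d^{-(1+\alpha)/2}\le\theta.\tag{5.1}$$
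We choose $B$ large in Section 5.3, and then $\theta$ small depending on $B$. The notation $o(\cdot)$ refers to $\theta\to0$. Nothing depends on $t_*$.

Note that $d^{-1-\alpha}\le\theta^2$, $d^{-1/2-\alpha}\le\theta$, $d\ge\theta^{-2/3}$ and $\|\varepsilon\|_{L^\infty}\lesssim\theta$. Therefore
$$\begin{gathered}|G|\lesssim\theta^2r,\qquad|n|\lesssim(r+\theta)|\varepsilon|+\theta^2r,\qquad|P|\lesssim(r+\theta)\varepsilon^2+\theta^2r|\varepsilon|,\\|q_j|\lesssim\varepsilon^2+|\varepsilon|\sum_{i\ne j}|R_i|.\end{gathered}\tag{5.2}$$
Write $\mathcal D=\mathcal D(\varepsilon)$. By (3.2),
$$\|r\|_\omega^2\lesssim_B\nu,\qquad\|n\|_\omega^2\lesssim_B\theta^2(\mathcal D+\nu),\qquad\int\omega(|\varepsilon n|+|P|)\lesssim_B\theta\mathcal D+\theta^2\nu.\tag{5.3}$$

We have $u_t+c_ju_x=\partial_x(A\varepsilon+c_j\varepsilon-n)+\sum_{i}(c_j-c_i)\partial_xR_i$. Differentiating the first condition in (4.1) thus gives
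$$|\mu_j|\lesssim\|\varepsilon\|+\theta^2.\tag{5.4}$$
In particular Section 3 applies. Distances between waves with different $\bar c_j$ grow linearly, so
$$\int_0^{t_*}\nu_*\,dt\lesssim\theta^2,\qquad\text{where }\ \nu_*=\sum_{\bar c_i\ne\bar c_j}|z_i-z_j|^{-2-\alpha}.\tag{5.5}$$

### 5.2. System of ODE

**Lemma 11.** *We have*
$$\mathcal F_j=-\partial_jU+O(\nu_*)+o(\nu),\qquad|\dot{\mathcal F}_j|\lesssim\theta\nu+\nu_*+\theta^2|\dot c|.$$

*Proof.* Let $I_j=\{|x-z_j|\le d/2\}$. Its complement contributes $O(\nu\|G\|_{L^1})=o(\nu)$ to $\mathcal F_j$. On $I_j$,
$$G=f'(R_j)\sum_{i\ne j}R_i+O(d^{-2-2\alpha}).$$
Integration by parts gives $\mathcal F_j=-\sum_{i\ne j}\int_{I_j}f(R_j)\partial_xR_i+o(\nu)$. The first claim follows from Proposition 6(ii) and dominated convergence.

As a function of $(c,z)$, $\mathcal F_j$ is invariant under common translations. Hence
$$\dot{\mathcal F}_j=\sum_{i\ne j}(\dot z_i-\dot z_j)\partial_{z_i}\mathcal F_j+\sum_i\dot c_i\partial_{c_i}\mathcal F_j.$$
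For $i\ne j$, $|\partial_{z_i}\mathcal F_j|\lesssim\int|\partial_xR_i\,\partial_xR_j|\lesssim|z_i-z_j|^{-2-\alpha}$. Also $|\partial_{c_i}\mathcal F_j|\lesssim d^{-1-\alpha}$, and $|\dot z_i-\dot z_j|\lesssim\theta$ if $\bar c_i=\bar c_j$. $\square$

**Lemma 12.** *We have*
$$|m'(c_j)\dot c_j-\mathcal F_j|\lesssim_B\mathcal D+\theta\nu,\qquad|\dot c|\lesssim_B\mathcal D+\nu.$$

*Proof.* Add (4.3) to (4.4) with $(\phi,\psi)=(0,\chi_j)$. By (4.1),
$$0=\mathcal F_j+\langle\mathfrak m,R_j\rangle+\mathcal J+\sum_i\Big[\langle(\delta_{ij}-\chi_j)(q_i-\mu_i\varepsilon),\partial_xR_i\rangle+\dot c_i\langle(\delta_{ij}-\chi_j)\varepsilon,\Lambda R_i\rangle\Big].$$
Lemmas 8 and 9 and (5.3) give $|\mathcal J|\lesssim_B\mathcal D+\theta^2\nu$. By (3.2) and (5.2), the sum is $O_B(\theta\nu+\theta\nu^{1/2}\mathcal D^{1/2}+\theta|\dot c|)$.

For $i\ne j$ we have $\langle\partial_xR_i,R_j\rangle=O(\nu)$. To see this, split the line at the midpoint of $z_i,z_j$ and integrate by parts on the half containing $z_i$. Therefore
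$$\langle\mathfrak m,R_j\rangle=-m'(c_j)\dot c_j+O(\theta\nu+\theta^2|\dot c|).$$
Since $|\mathcal F_j|\lesssim\nu$, we obtain the second estimate, and then the first. $\square$

Next we show that $\mu_j$ is almost a time derivative. Let $\zeta$ be an even smooth cut-off, supported in $[-1,1]$ and equal to $1$ near $0$. Put
$$Z_j=\sigma_j\,\zeta\big(\theta^{1/2}(x-z_j)\big)\int_0^{x-z_j}\Lambda Q_{\bar c_j},\qquad\xi_j=\langle\varepsilon,Z_j\rangle.$$

**Lemma 13.** *We have $|\xi_j|\lesssim\theta^{-1/4}\|\varepsilon\|$ and*
$$|\dot\xi_j+m'(\bar c_j)\mu_j|\lesssim_B\theta^{1/4}\|\varepsilon\|+\theta^2+\theta\mathcal D.$$

*Proof.* The function $Z_j$ is bounded, $\|Z_j\|_2\lesssim\theta^{-1/4}$, and $\|\partial_xZ_j-\Lambda R_j\|_{H^1}\lesssim\theta^{1/4}$. By (4.2),
$$\dot\xi_j=-\langle L_j\varepsilon+\mu_j\varepsilon-q_j-G,\partial_xZ_j\rangle+\langle\mathfrak m,Z_j\rangle.$$
On the support of $Z_j$ the other waves are $O(\theta^2)$, because $\theta^{-1/2}\ll d$. Also $\langle L_j\varepsilon,\Lambda R_j\rangle=-\langle\varepsilon,R_j\rangle=O(\theta^2)$ by (4.1). So the first product is $O(\theta^{1/4}\|\varepsilon\|+\theta^2)$.

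In the second product, $\langle\partial_xR_j,Z_j\rangle=-m'(\bar c_j)+O(\theta^{1/4})$, and $\langle\Lambda R_j,Z_j\rangle=0$ by parity. The other waves contribute $O(\theta^{3/2}(|\mu|+|\dot c|))$. We conclude by (5.4) and Lemma 12. $\square$

### 5.3. Monotonicity

Put $w_k=2^k$, $c_0=\bar c_1$ and $c_{N+1}=\bar c_N$. Define
$$\phi=\sum_{k=0}^{N+1}w_k\chi_k,\qquad\psi=\sum_{k=0}^{N+1}w_kc_k\chi_k,\qquad\widetilde{\mathcal L}=\mathcal L(\phi,\psi)-\sum_{j=1}^N\frac{w_j}{m'(\bar c_j)}\,\xi_j\mathcal F_j.$$

**Proposition 14.** *For $B$ large and then $\theta$ small,*
$$\frac d{dt}\widetilde{\mathcal L}+\lambda\mathcal D\lesssim_B(\theta^{1/4}\|\varepsilon\|+\theta^2)\nu+\theta^{3/4}\nu_*.$$

*Proof.* Call a term *negligible* if it is bounded by
$$CB^{-\alpha/2}\mathcal D+C_B(\theta\mathcal D+\theta^2\nu+\theta\nu_*).$$
By Young's inequality, $C_B\theta\nu^{1/2}\mathcal D^{1/2}$ is negligible. We estimate the terms of (4.4).

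***Estimate on $\mathcal J$.*** The sequences $w_k$ and $w_kc_k$ increase by steps bounded from below. By Lemma 8, the four functions $\phi_x$, $\psi_x$, $-\phi_t$ and $-\psi_t+\sum_jw_j\dot c_j\chi_j$ belong to $\mathcal W$ and are comparable to $\omega$.

The terms $\dot c_j\int\chi_j\varepsilon^2$ are negligible by Lemma 12. The terms containing $n$ or $P$ are negligible by (5.3) and Lemma 9. That lemma also shows that $\langle\phi_t\varepsilon,A\varepsilon\rangle$ and $\langle\psi\varepsilon,\partial_xA\varepsilon\rangle$ are nonpositive up to negligible terms. Hence, up to negligible terms,
$$\mathcal J\le-\frac{\alpha+1}2\int\phi_x(A\varepsilon)^2-\lambda\|\varepsilon\|_\omega^2\le-\lambda\mathcal D,$$
with $\lambda$ independent of $B$.

***Estimate on the terms with $q_j$.*** We have $c_j\phi-\psi=\sum_{k\ne j}w_k(c_j-c_k)\chi_k$. By (3.2), the part $\varepsilon^2$ of the bound (5.2) on $q_j$ contributes $O_B(\theta^2\nu)$. It remains to bound
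$$\theta\,|c_j-c_k|\,\|\chi_kR_i\,\partial_xR_j\|_2,\qquad i\ne j,\ k\ne j.$$
On the half-line of points closer to $z_j$ than to $z_i$, the norm is $O_B(d^{-1-\alpha}\|g_j\|_2)=O_B(\theta\nu)$.

On the other half-line, $|\partial_xR_j|\lesssim|z_i-z_j|^{-2-\alpha}$. If $k\ne i$, the norm there is $O_B(\theta\nu)$ by (3.3). If $k=i$, we use $|c_j-c_i||z_i-z_j|^{-2-\alpha}\lesssim\theta\nu+\nu_*$. All these terms are negligible.

***Estimate on the terms with $\mu_j$.*** Since $\langle L_j\varepsilon,\partial_xR_j\rangle=0$, (3.2) gives
$$|\langle W_j,\partial_xR_j\rangle+w_j\mathcal F_j|\lesssim_B\int g_j(|A\varepsilon|+|\varepsilon|+|G|)+\|\partial_x[A,\phi]\varepsilon\|_{1/\omega}\|R_j\|_\omega\lesssim_B\nu^{1/2}\mathcal D^{1/2}+\theta^2\nu.$$
As $|\mu_j|\lesssim\theta$, these terms equal $-\sum_jw_j\mu_j\mathcal F_j$ up to negligible ones.

***Estimate on the terms with $\dot c_j$.*** We have
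$$\langle W_j,\Lambda R_j\rangle=\tfrac12\langle A\varepsilon,\phi\Lambda R_j\rangle+\tfrac12\langle\varepsilon,\phi A\Lambda R_j\rangle+\langle(\psi-\phi f'(R_j))\varepsilon-\phi G,\Lambda R_j\rangle.$$
The identity $L_j\Lambda R_j=-R_j$ gives $|A\Lambda R_j|\lesssim\langle x-z_j\rangle^{-1-\alpha}$. By (3.3) and (5.3),
$$\|(\phi-w_j)\Lambda R_j\|_{H^1}+\|(\phi-w_j)A\Lambda R_j\|_2+\|(\psi-w_jc_j)\Lambda R_j\|_2\lesssim_B\theta.$$
Hence $\langle W_j,\Lambda R_j\rangle=-w_j\langle\varepsilon,R_j\rangle+O_B(\theta^2)=O_B(\theta^2)$. These terms are negligible by Lemma 12.

***Conclusion.*** Up to negligible terms,
$$\frac d{dt}\widetilde{\mathcal L}\le-\lambda\mathcal D-\sum_j\frac{w_j}{m'(\bar c_j)}\Big[\big(\dot\xi_j+m'(\bar c_j)\mu_j\big)\mathcal F_j+\xi_j\dot{\mathcal F}_j\Big].$$
We bound the bracket by Lemmas 11–13. The multiples of $\mathcal D$ are absorbed by taking $B$ large and then $\theta$ small. $\square$

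From now on $B$ is fixed, and we drop the subscript.

**Proposition 15.** *Suppose that, for some fixed numbers $s_j$,*
$$\sum_js_j\mathcal F_j\ge\lambda\nu-C\nu_*\qquad\text{on }[0,t_*].\tag{5.6}$$
*Then*
$$\sup_{[0,t_*]}\|\varepsilon\|^2+\int_0^{t_*}\mathcal D\lesssim\|\varepsilon(0)\|^2+\theta^{5/2},\qquad\int_0^{t_*}\nu\lesssim\theta.$$

*Proof.* The quantity $\sum_js_jm(c_j)$ varies by $O(\theta)$. So Lemma 12, (5.5) and (5.6) give
$$\int\nu\lesssim\theta+\int\mathcal D.$$
By Appendix C, and since $|\xi_j\mathcal F_j|\lesssim\theta^3$, we have $\lambda\|\varepsilon\|^2-C\theta^3\le\widetilde{\mathcal L}\le C(\|\varepsilon\|^2+\theta^3)$. Integrating Proposition 14,
$$\sup\|\varepsilon\|^2+\int\mathcal D\lesssim\|\varepsilon(0)\|^2+\theta^{11/4}+\big(\theta^{1/4}\sup\|\varepsilon\|+\theta^2\big)\Big(\theta+\int\mathcal D\Big).$$
Young's inequality gives the first bound, and the second follows. $\square$

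### 5.4. Conclusion for admissible configurations

*Proof of Theorem 3.* Let $u$ be smooth, and put $\theta=K\delta$ with $K$ large. By Proposition 10, $\|\varepsilon(0)\|\lesssim e+\delta^2$, and (5.1) holds strictly at $t=0$. Suppose that it holds on $[0,t_*]$.

By admissibility,
$$-\sum_jj\,\partial_jU=(1+\alpha)\sum_{i<j,\ \bar c_i=\bar c_j}\frac{(j-i)\kappa(\bar c_j)}{(z_j-z_i)^{2+\alpha}}\ge\lambda\nu-C\nu_*.$$
So (5.6) holds with $s_j=j$, by Lemma 11. Proposition 15 and Lemmas 11 and 12 now give
$$\sup(\|\varepsilon\|+|\mu|)\lesssim e+\theta^{5/4},\qquad\int(\nu+|\dot c|)\lesssim\theta,\qquad\int|m'(c_j)\dot c_j+\partial_jU|=o(\theta).\tag{5.7}$$

Consider the energy of the $N$-body problem,
$$\mathcal H=\sum_j\int_{\bar c_j}^{c_j}(s-\bar c_j)m'(s)\,ds+U(z)\approx|c-\bar c|^2+U(z).$$
Since $\sum_j\bar c_j\partial_jU=0$,
$$\dot{\mathcal H}=\sum_j(c_j-\bar c_j)\big(m'(c_j)\dot c_j+\partial_jU\big)+\sum_j\mu_j\partial_jU.$$
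Therefore
$$|\mathcal H(t)-\mathcal H(0)|\lesssim e\theta+o(\theta^2).\tag{5.8}$$
We have $\mathcal H(0)\lesssim\delta^2$. The potential $U$ controls the gaps between waves with the same $\bar c_j$, and the other gaps increase. So the left side of (5.1) is at most $C\sqrt K\,\delta+o(\theta)$. This is less than $\theta/2$ if $K$ is large and then $\delta$ is small.

By continuity, (5.1), (5.7) and (5.8) hold for all $t\ge0$. This proves (1.2) and the assertion on (1.3). These bounds extend to all solutions by Appendix A. Finally, $c$ has bounded variation and so converges. Since $d$ is Lipschitz and $\int_0^\infty\nu<\infty$, we have $d\to\infty$. $\square$

This proves that admissible configurations are stable. The last assertion of Theorem 2 follows from the symmetry $u(t,x)\mapsto u(-t,-x)$.

*Proof of Corollary 4.* Apply Theorem 3 from a time $t_0$, and let $t_0\to-\infty$. The parameters do not depend on $t_0$, and $e\to0$. This gives the first part.

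Let $N=2$ and $\gamma=(1+\delta,1-\delta)$. By (4.1), $\langle\varepsilon,R_j\rangle=O(\|\varepsilon\|^2)=O(\delta^{5/2})$. Expanding $M$ and $E$ as $t\to\pm\infty$ gives
$$\sum_jm(c_j^+)=\sum_jm(\gamma_j)+O(\delta^{5/2}),\qquad\sum_jE(Q_{c_j^+})=\sum_jE(Q_{\gamma_j})+O(\delta^{5/2}).$$
As a function of $m(c)$, $E(Q_c)$ has second derivative $-1/m'(c)<0$. It follows that $(m(c_1^+)-m(c_2^+))^2$ and $(m(\gamma_1)-m(\gamma_2))^2$ differ by $O(\delta^{5/2})$. Hence $c^+$ is a permutation of $\gamma$, up to $O(\delta^{3/2})$. Since $d\to\infty$ and $\dot z=c+O(\delta^{5/4})$, the faster wave is on the right.

When $d$ is minimal, $c_1-c_2=O(\delta^{5/4})$. By (1.3), $m(c_1)+m(c_2)=2m(1)+o(\delta)$. So $c_j=1+o(\delta)$ at that time, and (5.8) gives $\kappa(1)d^{-1-\alpha}=m'(1)\delta^2+o(\delta^2)$. $\square$

### 5.5. Instability of the other configurations

Suppose that a configuration is stable but not admissible. Then all solutions starting close enough to it satisfy (5.1) for all $t\ge0$, with $\theta$ as small as we wish.

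If $\bar c_k>\bar c_{k+1}$ for some $k$, then (5.4), which does not use the ordering, shows that $z_{k+1}-z_k$ decreases linearly. This is impossible.

Otherwise the speeds are nondecreasing, and there is $k$ with $\bar c_k=\bar c_{k+1}$ and $\sigma_k=-\sigma_{k+1}$. Take $u(0)=T(\gamma,y)$, where $\gamma_k=\bar c_k+\delta$, $\gamma_{k+1}=\bar c_k-\delta$, and $\gamma_j=\bar c_j$ otherwise. Let $y_{k+1}-y_k=\delta^{-1}$, and let the other gaps be $\delta^{-10}$.

For $t\le\delta^{-3}$ the other gaps remain much larger than $d=z_{k+1}-z_k$. Lemma 11 then gives $\mathcal F_k\ge\lambda\nu$ and $\mathcal F_{k+1}\le-\lambda\nu$, so (5.6) holds.

Fix $t_*\le\delta^{-3}$. Let $\theta\gtrsim\delta$ be the supremum of the left side of (5.1) on $[0,t_*]$, and put $X=\delta+\int_0^{t_*}\nu$. Proposition 15, Lemma 12 and $|\dot d|\lesssim\theta$ give, on $[0,t_*]$,
$$\|\varepsilon\|\lesssim\theta^{5/4},\qquad|c-\bar c|\lesssim X+\theta^2,\qquad d^{-1-\alpha}\lesssim\theta X.$$
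Hence $\theta\lesssim X$. Lemma 12 also gives $(c_k-c_{k+1})(t_*)\ge\lambda X-C\theta^2$. By (5.4),
$$-\dot d(t_*)\ge\lambda X-C\theta^{5/4}\gtrsim\delta.$$
So $d$ would vanish before the time $C\delta^{-2}$. This contradiction proves Theorem 2. $\square$

## 6. Proof of Theorem 5

### 6.1. Bootstrap setting

By symmetry and Appendix A, it suffices to prove the estimates for smooth solutions and $t\ge0$. We use the standard modulation [MMT, MM1]
$$\langle\varepsilon,R_j\rangle=\langle\varepsilon,(x-z_j)R_j\rangle=0.$$
Assume that, on $[0,t_*]$,
$$\|\varepsilon\|+|c-\bar c|+e^{-d/2}\le\theta:=K\delta.\tag{6.1}$$
Put
$$I=e^{-0.95d}\le\theta^{1.9},\qquad\mathcal N^2=\int e^{-\rho/20}\varepsilon^2.$$
The functions $R_j$, $\Lambda R_j$ and their derivatives are $O(e^{-0.99|x-z_j|})$. Therefore
$$\|G\|_2\lesssim I,\qquad\int|q_j|e^{-0.98|x-z_j|}\lesssim\mathcal N^2+I\mathcal N.$$
We differentiate the orthogonality conditions, using (4.2), (4.3) and the identity $(A+1-f'(Q))(Q+xQ')=(3-p)Q^p-2Q$. This gives
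$$|\dot c|\lesssim\mathcal N^2+I,\qquad\mu_j=\frac{2(p-3)}{\|Q\|_2^2}\langle\varepsilon,Q^p(\cdot-z_j)\rangle+O(\theta\mathcal N+I).\tag{6.2}$$

### 6.2. Monotonicity

Let $\Theta(x)=\frac2\pi\arctan e^x$. We choose $b$ large, then $B\gg b$, then $\theta$ small. Put
$$\phi=1+2\sum_j\Theta\Big(\frac{x-z_j}B\Big),\qquad\psi=1+\sum_j\Big[\Theta\Big(\frac{x-z_j}B\Big)+\Theta\Big(\frac{x-z_j}b\Big)\Big].$$

**Proposition 16.** *We have $\frac d{dt}\mathcal L(\phi,\psi)+\frac\lambda b\mathcal N^2\lesssim_BI^2$.*

*Proof.* Here a term is negligible if it is bounded by $CB^{-1}\mathcal N^2+C_BI^2$. For $A=-\partial_x^2$,
$$\langle av,Av\rangle=\int av_x^2-\frac12\int a_{xx}v^2,\qquad\langle av,\partial_xAv\rangle=-\frac32\int a_xv_x^2+\frac12\int a_{xxx}v^2,$$
$$\partial_x[A,a]v=-2a_xv_{xx}-3a_{xx}v_x-a_{xxx}v.$$
Each further derivative of $\phi_x$ gains a factor $B^{-1}$. Moreover,
$$\int\phi_xn^2\lesssim B^{-1}\mathcal N^2+\theta^2\int\phi_x\varepsilon^2+I^2,\qquad|P|\lesssim(R+\theta)\varepsilon^2+|G\varepsilon|.$$
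So the steps of width $B$ contribute to $\mathcal J$ at most $-\lambda\int\phi_x(\varepsilon^2+\varepsilon_x^2+\varepsilon_{xx}^2)$, plus negligible terms.

Let $\vartheta_j=\Theta((x-z_j)/b)-\frac12$. Then
$$|\phi-2j|+|\psi-2jc_j-\vartheta_j|\lesssim B^{-1}\langle x-z_j\rangle.$$
In the $j$-th bracket of (4.4), we move all derivatives off $\varepsilon$ and replace $(\phi,\psi)$ by $(2j,\,2jc_j+\vartheta_j)$. The error is negligible. By (6.2), so are $\mu_j\mathcal F_j$ and the terms with $\dot c_j$. What remains is $\sum_jV_j$, where
$$V_j=\int\vartheta_j'\Big(-\frac32\varepsilon_x^2-\frac{\dot z_j}2\varepsilon^2+\varepsilon n-P\Big)+\frac12\int\vartheta_j'''\varepsilon^2+\langle\vartheta_j(\mu_j\varepsilon-q_j),\partial_xR_j\rangle.$$

Put $v_j(x)=\varepsilon(x+z_j)\operatorname{sech}^{1/2}(x/b)$. We have
$$\pi b\,\vartheta_j'(x+z_j)=\operatorname{sech}(x/b),\qquad\pi b\,\vartheta_j(x+z_j)=x+O(|x|^3b^{-2}),$$
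$$\varepsilon n-P=\tfrac12f'(R)\varepsilon^2+O(\theta\varepsilon^2),\qquad q_j=\tfrac12f''(R_j)\varepsilon^2+O\Big(\theta\varepsilon^2+|\varepsilon|\sum_{i\ne j}R_i\Big).$$
For $i\ne j$, $\int\vartheta_j'R_i\varepsilon^2\lesssim e^{-d/b}\mathcal N^2$. Using (6.2) we obtain, up to negligible terms,
$$V_j=-\frac1{\pi b}\Big(H^*(v_j)+O(b^{-1})\|v_j\|_{H^1}^2\Big).$$
The products $\langle v_j,Q\rangle$ and $\langle v_j,xQ\rangle$ are $O(b^{-1}\|v_j\|_2)$, and $\sum_j\|v_j\|_2^2\ge\mathcal N^2$. Proposition 7 thus gives $\sum_jV_j\le-\lambda b^{-1}\mathcal N^2$, up to negligible terms. It remains to take $B\gg b$. $\square$

We now fix $b$ and $B$.

### 6.3. Repulsion

For $0\le k<N$, let $R_>=\sum_{j>k}R_j$ and $R_<=R-R_>$. The part of $\mathfrak m$ with indices $j>k$ equals
$$-\partial_tR_>+\partial_x\Big(AR_>-\sum_{j>k}f(R_j)\Big).$$
Summing (4.3) over $j>k$ therefore gives
$$\begin{aligned}\frac d{dt}M(R_>)&=\Big\langle f(R)-\sum_{j\le k}f(R_j),\partial_xR_>\Big\rangle+O(\mathcal N^2+I^2)\\&=-\int f(R_>)\,\partial_xR_<+O(\mathcal N^2+I^2).\end{aligned}$$
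For the second equality we kept $f(R_>)+f'(R_>)R_<$. Every other monomial contains either $R_<^2R_>$ or some $R_iR_{i'}$ with $i<i'\le k$, and contributes $O(I^2)$.

Let $k\ge1$. The region $x\le z_k$ contributes $O(I^2)$ to the last integral, and $\partial_xR_<<0$ on $x>z_k$. Keeping only $|x-z_{k+1}|\le1$, we find
$$\frac d{dt}M(R_>)\ge\lambda e^{-1.05(z_{k+1}-z_k)}-C(\mathcal N^2+I^2).\tag{6.3}$$
Now $M(R_>)$ varies by $O(\theta)$, and $I^2\le\theta^{1.7}e^{-1.05d}$. Summing over $k$ and integrating,
$$\int I^2\lesssim\theta^{1.7}\Big(\theta+\int\mathcal N^2\Big).$$
Together with Proposition 16 and Appendix C, this gives, for $\delta$ small depending on $K$,
$$\sup\|\varepsilon\|^2+\int_0^{t_*}(\mathcal N^2+I^2)\lesssim\delta^2+\theta^{2.7}\lesssim\delta^2.\tag{6.4}$$

### 6.4. Conclusion

Let $S=E+M$. At $t=0$, expansion around $T(\bar c,y)$ gives $S(u)=NS(Q)+O(\delta^2)$. At time $t$, orthogonality gives $S(u)=S(R)+O(\|\varepsilon\|^2+\theta I)$. Moreover,
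$$S(Q_c)\le S(Q)-\lambda(c-1)^2,\qquad F(R)-\sum_jF(R_j)\ge\sum_{i\ne j}R_i^pR_j,$$
and $\langle(A+1)R_i,R_j\rangle=\int R_i^pR_j+O(\theta I)$ for $i\ne j$. Hence
$$|c-\bar c|^2+e^{-(1+C\theta)d}\lesssim|c-\bar c|^2+\sum_{i<j}\int R_iR_j^p\lesssim\delta^2.$$
Since $\theta|\log\delta|\to0$, we get $d\ge2|\log\delta|-C$, with $C$ independent of $K$. This improves (6.1) for $K$ large, and proves stability.

By (6.4), $d\to\infty$. Each $M(R_>)$ is bounded, and its derivative is bounded from below by an integrable function. So each $M(R_>)$ converges, and $c(t)$ has a limit $c^+$.

For the last assertion we argue as in [MM1]. Use (4.4) with
$$\phi=\psi=\Theta\big((x-t/4-x_0)/B\big),$$
and also with the same $\psi$ and $\phi=0$. The first step of Proposition 16 applies to $\mathcal J$, and the brackets in (4.4) are $O(\mathcal N^2+I^2)$. In both cases,
$$\mathcal L(t)\le\mathcal L(t_0)+C\int_{t_0}^t(\mathcal N^2+I^2)\qquad(t\ge t_0).$$
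This inequality passes to $H^1$ solutions. Its right side is arbitrarily small if we take $t_0$ large and then $x_0$ large. Now
$$\int\psi(\varepsilon_x^2+\varepsilon^2)\le2\mathcal L(\psi,\psi)+C\mathcal L(0,\psi)+CI^2,$$
and $\psi\ge\frac12$ on $x>t/2$ for large $t$. Thus $\|\varepsilon(t)\|_{H^1(x>t/2)}\to0$. $\square$

## Appendix A. Well-posedness

Equation (1.1) is globally well-posed in $H^{\alpha/2}$. The flow is continuous, locally uniformly in time, it preserves $H^\infty$, and it conserves $M$ and $E$. See [HIKK] for $p=2$ and [G] for $p=3$ in range (F), and [KPV] for range (L).

The modulation parameters depend continuously on $u$. Our bounds on suprema, on total variations and on the integrals of $\nu$, $\mathcal N^2$ and $I^2$ therefore pass from smooth solutions to all solutions. The $C^1$ regularity of $z$ and the bound (5.4) use only the weak form of (1.1).

## Appendix B. Proof of Lemma 9

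**Long-range part.** Let $\omega^*(x,x')$ be the supremum of $\omega$ between $x$ and $x'$, and put
$$\mathcal Tv(x)=\int_{|x-x'|>B}\omega^*(x,x')\,|x-x'|^{-1-\alpha}|v(x')|\,dx'.$$
Define
$$e_1(y)=(|y|/B)^{\beta/2}|y|^{-(1+\alpha)/2}\mathbf 1_{|y|>B},\qquad e_2(x)=(B+\rho(x))^{-(1+\alpha)/2}.$$
Since $\beta<\alpha$, we have $\|e_1\|_2^2+\|e_2\|_2^2\lesssim B^{-\alpha}$. Apply (3.1) from $x$ and from $x'$, and take the geometric mean. For $|x-x'|>B$ this gives
$$\frac{\omega^*(x,x')\,|x-x'|^{-1-\alpha}}{\sqrt{\omega(x)\omega(x')}}\lesssim\big(e_1(x-x')+e_2(x)\big)\big(e_1(x-x')+e_2(x')\big).$$
We use Young's inequality for the kernel $e_1^2$, and the Hilbert–Schmidt norm for the three others. Thus
$$\|\mathcal Tv\|_{1/\omega}\lesssim B^{-\alpha}\|v\|_\omega.\tag{B.1}$$

**First estimate.** Let $A_0$ be the operator obtained from $A$ by restricting $J$ to $|y|\le B$. Put
$$\Xi(x)=\int_{|y|\le B}(v(x)-v(x-y))^2J(y)\,dy.$$
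Then $2vA_0v=A_0(v^2)+\Xi$. By (3.1), $\omega(x-y)\approx\omega(x)$ for $|y|\le B$, so $|A_0a|\lesssim B^{-\alpha}\omega$. Also $|a(A-A_0)v|\lesssim B^{-\alpha}\omega|v|+\mathcal Tv$. Hence
$$\langle av,Av\rangle=\frac12\int a\,\Xi+O\big(B^{-\alpha}\|v\|_\omega^2\big).$$
This proves the first estimate. With $a=\sum_k\partial_x\Phi_k$, it also gives $\int\omega\,\Xi\lesssim\mathcal D(v)$.

**Second estimate.** We have
$$[A,\phi]v(x)=\mathrm{p.v.}\int(\phi(x)-\phi(x-y))v(x-y)J(y)\,dy.$$
Let $\Delta(y)=\phi(x)-\phi(x-y)-y\phi_x(x)$. The $x$-derivative of the integrand is
$$-J(y)\,\partial_y\big(\Delta(y)v(x-y)\big)+\phi_x(x)\,yJ(y)\,\partial_y\big(v(x)-v(x-y)\big).$$
We integrate by parts, using $(yJ)'=-\alpha J$. The boundary terms at $y=\pm\eta$ add up to $O(\eta^{2-\alpha})$. We get
$$\partial_x[A,\phi]v-\alpha\phi_xAv=\mathrm{p.v.}\int\Delta(y)J'(y)v(x-y)\,dy.$$
The region $|y|>B$ contributes $O(\mathcal Tv)$.

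For $|y|\le B$, we have $\Delta(y)=-\frac12\phi_{xx}(x)y^2+O(B^{-2}\omega(x)|y|^3)$. Since $y^2J'(y)$ is odd, we may replace $v(x-y)$ by $v(x-y)-v(x)$ in the first term. By Cauchy–Schwarz, this region contributes at most
$$C\omega(x)\Big(B^{-\alpha/2}\,\Xi(x)^{1/2}+B^{-2}\int_{|y|\le B}|y|^{1-\alpha}|v(x-y)|\,dy\Big).$$
The estimate follows from (B.1), the bound on $\int\omega\,\Xi$ and Young's inequality.

**Third estimate.** It follows from the second, because $\partial_xA$ is skew-adjoint and so
$$2\langle\phi v,\partial_xAv\rangle=-\langle v,\partial_x[A,\phi]v+\phi_xAv\rangle.\qquad\square$$

## Appendix C. Coercivity of the functional

We show that, for the weights of Section 5.3 or Section 6.2,
$$\lambda\|\varepsilon\|^2-C\big(\theta\|G\|_2+\theta^4\big)\le\mathcal L(\phi,\psi)\le C\big(\|\varepsilon\|^2+\theta\|G\|_2\big).$$
Only the lower bound needs proof.

Fix a small $\eta>0$. With our choices of parameters, $\phi\approx\psi\approx1$, $|\phi_x|\le\eta$, and $|\psi/\phi-c_j|\le\eta$ on $|x-z_j|\le2/\eta$. Choose $\zeta_0,\dots,\zeta_N$ with $\sum_j\zeta_j^2=1$ and $|\zeta_j'|\lesssim\eta$. For $j\ge1$, take $\zeta_j$ equal to $1$ on $|x-z_j|\le1/\eta$ and supported in $|x-z_j|\le2/\eta$. Put $\varepsilon_j=\zeta_j\sqrt\phi\,\varepsilon$.

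For bounded $a$ with $|a'|\lesssim\eta$,
$$\langle a\varepsilon,A(a\varepsilon)\rangle-\langle a^2\varepsilon,A\varepsilon\rangle=\frac12\iint(a(x)-a(y))^2\varepsilon(x)\varepsilon(y)J(x-y)\,dx\,dy=O(\eta^\alpha\|\varepsilon\|_2^2).$$
For $\alpha=2$, the middle term is replaced by $\int a'^2\varepsilon^2$. It follows that $\sum_{j=0}^N\|\varepsilon_j\|^2\gtrsim\|\varepsilon\|^2$, and that
$$2\mathcal L=\langle(A+\psi/\phi)\varepsilon_0,\varepsilon_0\rangle+\sum_{j=1}^N\langle L_j\varepsilon_j,\varepsilon_j\rangle+o(1)\|\varepsilon\|^2+O(\theta\|G\|_2)$$
as $\eta,\theta\to0$.

Let $Y_j=Q_{\bar c_j}'$ in range (F), and $Y_j=xQ$ in range (L). By the modulation conditions, $\langle\varepsilon_j,R_j\rangle$ and $\langle\varepsilon_j,Y_j(\cdot-z_j)\rangle$ are $o(1)\|\varepsilon\|+O(\theta^2)$. Proposition 6(i) gives the lower bound. $\square$
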